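\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}[Cor]{Proposition}
\newtheorem{Lem}[Cor]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Cor]{Definition}
\newtheorem{Rem}[Cor]{Remark}

\renewcommand\ge{\geqslant} \renewcommand\le{\leqslant}
\def\R{{\mathbb R}} \def\C{{\mathbb C}} \def\Q{{\mathbb Q}}
\def\cL{{\mathcal L}} \def\e{\varepsilon}
\def\dd{\mathrm d} \def\db{\bar\partial}
\def\norm#1{\Vert #1\Vert}
\def\secref#1{\S\ref{#1}}
\def\Re{\operatorname{Re}} \def\Im{\operatorname{Im}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Optimal zero counting]{Optimal zero counting for trajectories of
polynomial vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $K$ be a compact piece of a complex trajectory of a polynomial
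  vector field in $\C^n$, with Zariski closure of dimension $\kappa$. We
  prove that a hypersurface of degree $d$ not containing $K$ meets it in
  $O(d^\kappa)$ points. Nothing is assumed about the coefficients of the
  field or about its invariant varieties, and the exponent is optimal for
  every trajectory.

  On the way we obtain a B\'ezout theorem with the optimal exponent for
  leaves of real algebraic foliations of any dimension. As an application
  we bound the number of rational points of height $H$ on transcendental
  planar images of $K$ by $O(\log^\kappa H)$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Consider a vector field
\begin{equation}
  \xi=\sum_{i=1}^n\xi_i(x)\frac{\partial}{\partial x_i},\qquad
  \xi_i\in\C[x_1,\ldots,x_n].
\end{equation}
We write $D(a,r)$ for the open disc of radius $r$ around $a\in\C$, and
put $D_r=D(0,r)$ and $D=D_1$. A function is called holomorphic on a
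closed disc if it is holomorphic on some neighborhood of it. Degrees
$d$ are always integers $\ge1$.

As in \cite{b:zeros}, a \emph{parametrized trajectory} of $\xi$ is a
holomorphic map $\phi:\bar D\to\C^n$ such that $\phi'$ and
$\xi\circ\phi$ are everywhere linearly dependent and
$\xi\circ\phi\not\equiv0$. It may pass through singular points of $\xi$.
Let $\kappa(\phi)$ be the dimension of the Zariski closure of
$\phi(\bar D)$. We prove the following.

\begin{Thm}\label{thm:main}
  Let $\phi$ be a parametrized trajectory of a polynomial vector field
  and $\kappa=\kappa(\phi)$. There is a constant $C_\phi$ such that for
  every $P\in\C[x_1,\ldots,x_n]$ of degree at most $d$ with
  $P\circ\phi\not\equiv0$,
  \begin{equation}\label{eq:main}
    \#\{z\in\bar D:P(\phi(z))=0\}\le C_\phi\, d^\kappa,
  \end{equation}
  where zeros are counted with multiplicities. Moreover, for $0<r\le1/2$,
  \begin{equation}\label{eq:bernstein}
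    \max_{\bar D}|P\circ\phi|\le r^{-C_\phi d^\kappa}
    \max_{\bar D_r}|P\circ\phi| .
  \end{equation}
\end{Thm}

The functions $P\circ\phi$ with $\deg P\le d$ form a space of dimension
at least $\binom{d+\kappa}\kappa$, so one of them has a zero of order at
least $\binom{d+\kappa}\kappa-1$. Hence both estimates have the correct
order of growth in $d$ for \emph{every} $\phi$.

For the order of a single zero at a non-singular point of $\xi$, the
bound $O(d^\kappa)$ is due to Nesterenko \cite{nesterenko}; see also
Gabrielov \cite{gabrielov}. Counting all zeros in a fixed disc is harder,
because the trajectory can be extremely close to invariant varieties of
high degree. For exponential polynomials the optimal count is due to
Tijdeman \cite{tijdeman}, and polynomial bounds for various graphs of
entire functions were given by Coman--Poletsky \cite{cp} and Brudnyi
\cite{brudnyi}. For an arbitrary vector field Novikov and Yakovenko
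\cite{ny} gave an explicit bound which is an iterated exponential in
$d$. Binyamini \cite{b:zeros} proved the bound
$O(d^{2\kappa(m+1)}\log d)$ for fields over $\bar\Q$ with constructible
orbits in an invariant $\bar\Q$-variety of dimension $m$. Recently
Binyamini and Salant \cite{bs} proved the bound $O((d+h(P))^n)$, where
$h$ is the logarithmic height, for Zariski dense trajectories when $\xi$
and $P$ are defined over a number field and a global or arithmetic form
of Nesterenko's D-property holds. Theorem~\ref{thm:main} removes the
arithmetic hypotheses, the dependence on the height, and all conditions
on invariant varieties.

The estimate is also uniform in the equation and in the solution.

\begin{Thm}\label{thm:uniform}
  Let $y:D_2\to\C^{n-1}$ be a holomorphic solution of $y'=f(t,y)$, where
  $f$ is a polynomial map of degree at most $\delta$. Suppose that $|y|$
  and the coefficients of $f$ are bounded by $R$. If $\deg P\le d$ and
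  $P(t,y(t))\not\equiv0$, then this function has at most
  $C(n,\delta,R)\,d^n$ zeros in $\bar D$.
\end{Thm}

Our starting point is a real theorem, valid in all dimensions. Let
$\xi_1,\ldots,\xi_m$ now be real polynomial vector fields on $\R^n$. By
a \emph{leaf} we mean a connected, injectively immersed, real analytic
submanifold $\cL\subset\R^n$ such that $\xi_1(p),\ldots,\xi_m(p)$ is a
basis of $T_p\cL$ for every $p\in\cL$. Graphs of real Noetherian chains
are the main example.

\begin{Thm}\label{thm:real}
  Let $\cL$ be a leaf of dimension $m$ whose Zariski closure has
  dimension $\kappa$, and let $K\subset\cL$ be compact. There is a
  constant $C$ such that any real polynomials $P_1,\ldots,P_m$ of degree
  at most $d$ have at most $Cd^\kappa$ common zeros in $K$ at which their
  differentials along $\cL$ are independent. If $K$ has non-empty
  interior in $\cL$ then the order $d^\kappa$ is attained.
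\end{Thm}

For Pfaffian chains this is the order of growth in $d$ given by
Khovanskii's theorem \cite{khovanskii}. For Noetherian chains,
Khovanskii's conjecture that an effective bound exists was proved by
Binyamini \cite{b:ln}. Polynomial dependence on $d$ is predicted by
\cite[Conjecture~29]{bn}. It was obtained in \cite{b:foliations} over
number fields, with bounds that also involve heights and the distance to
the locus of improper intersections.

\subsection{Application: rational points}

For $S\subset\C^2$ let $\mathcal N(S,H)$ be the number of points of
$S\cap\Q^2$ whose coordinates have height at most $H$. The following
replaces the exponent $2\kappa(m+1)$ in \cite{b:zeros} by $\kappa$, and
applies to all vector fields.

\begin{Cor}
  Let $\phi$ be a parametrized trajectory, $\kappa=\kappa(\phi)$, and
  $\Phi=(P_1\circ\phi,P_2\circ\phi)$ with $P_1,P_2\in\C[x_1,\ldots,x_n]$.
  If $\Phi(\bar D)$ lies on no algebraic curve then
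  $\mathcal N(\Phi(\bar D),H)=O(\log^\kappa H)$ as $H\to\infty$.
\end{Cor}
\begin{proof}
  By Masser \cite[Proposition~2]{masser}, if $\Phi$ is holomorphic on
  $\bar D(a,2r)$ then the rational points of height at most $H$ in
  $\Phi(\bar D(a,r))$ lie on one curve $\{Q=0\}$ of degree $O(\log H)$.
  Cover $\bar D$ by finitely many such discs and apply
  Theorem~\ref{thm:main} to the polynomials $Q(P_1,P_2)$.
\end{proof}

\subsection{Outline of the proof of Theorem~\ref{thm:main}}

We first prove Theorem~\ref{thm:real} (\secref{sec:real}). Locally the
leaf is cut out of its Zariski closure by transcendental first
integrals. Khovanskii's Rolle method \cite{khovanskii} eliminates these
equations one at a time, leaving $\kappa$ equations of degree $O(d)$ that
involve only \emph{derivatives} of the first integrals. We choose the
first integrals at random. Their transversal derivatives then behave as
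free variables, and the expected number of solutions is bounded by the
volume of an algebraic variety of degree $O(d^\kappa)$.

A complex trajectory is a real surface whose real Zariski closure has
dimension at most $2\kappa$. Let $V_d$ be the space of restrictions to it
of polynomials of degree at most $d$. Applied to the arguments of
$F,G\in V_d$, Theorem~\ref{thm:real} gives
\begin{equation}\label{eq:area-intro}
  \int\big|\dd\log|F|\wedge\dd\log|G|\big|=O(d^{2\kappa}).
\end{equation}
This is a transcendental version of the bound of Passare and Rullg\aa rd
\cite{pr} for the area of an amoeba. We use the differential equation
only through \eqref{eq:area-intro}.

To halve the exponent, suppose that $V_d$ contained the functions
$e^{\lambda z}$ with $|\lambda|\approx\rho$. Taking them for $G$ we would
get $\int|F'/F|=O(d^{2\kappa}/\rho)$, and $\int|F'/F|$ controls the
number of zeros. So we would like to reach $\rho\approx d^\kappa$. It is
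enough that $V_d$ \emph{approximate} all holomorphic functions, with
error $e^{-\rho}$, relative to some subharmonic weight. In
\secref{sec:approx} we show that such a $\rho$ can be doubled by
multiplying with powers of elements of low degree that oscillate quickly.

In \secref{sec:proof} we assume that the best constant $\Lambda$ in the
desired inequality, for degrees up to some $d_0$, is large. Dimension
counting and the definition of $\Lambda$ supply enough oscillating
elements to reach $\rho=d^\kappa/\Lambda^{O(1)}$. Next,
\eqref{eq:area-intro} shows that rapid oscillation in degree $d$ forces
rapid oscillation in somewhat lower degrees. Using these lower degree
elements we push $\rho$ beyond $d^\kappa$, which contradicts
\eqref{eq:area-intro}.

\section{Real leaves}\label{sec:real}

\subsection{Local form of the foliation}

Let $X\subset\C^n$ be the Zariski closure of $\cL$. It is irreducible
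and defined over $\R$. Its ideal is stable under the $\xi_i$, so their
local flows preserve $X$ and $\Sing X$. If $\Sing X$ met $\cL$ it would
contain an open part of $\cL$, hence all of $\cL$, which is impossible.
Thus $X(\R)$ is a manifold of dimension $\kappa$ near each point of
$\cL$. The polyvectors $[\xi_i,\xi_j]\wedge\xi_1\wedge\cdots\wedge\xi_m$
vanish on $\cL$ and therefore on $X$. So the $\xi_i$ define a foliation
of $X(\R)$ near each point of $\cL$.

Fix $p\in\cL$. After renumbering, $x_1,\ldots,x_m$ are coordinates on
$\cL$ and $x_1,\ldots,x_\kappa$ are coordinates on $X$ near $p$. Let
$\partial_1,\ldots,\partial_\kappa$ be the coordinate vector fields on
$X$. The foliation is spanned by fields
\begin{equation}\label{eq:graph}
  \partial_i+\sum_{j=m+1}^\kappa a_{ij}\partial_j,\qquad i=1,\ldots,m.
\end{equation}
The $\partial_j$ and $a_{ij}$ are rational on $X$ and regular at $p$.
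Adding the inverse of a common denominator as a new coordinate, we may
assume that they are polynomial.

Put $q=\kappa-m$ and $s=(x_{m+1},\ldots,x_\kappa)$. If $q=0$ the upper
bound is B\'ezout's theorem, so assume $q\ge1$. By the Frobenius theorem
there are a coordinate ball $U\subset X(\R)$ around $p$ and an analytic
first integral $u:U\to\R^q$ such that $u(p)=0$ and
$\partial u/\partial s$ is invertible on $U$.

\subsection{Random first integrals}

Let $Q:\R^q\to\R^q$ be a polynomial map of degree at most $q$ with
$Q(0)=0$. Its coefficients form a vector in some $\R^M$, and we take
this vector uniformly distributed in $[-1,1]^M$. Put
\[
  c=(c_1,\ldots,c_q)=Q\circ u,\qquad
  y(x,Q)=\big(\partial_s^\alpha c_l(x)\big)_{1\le l\le q,\ 1\le|\alpha|\le q}
  \in\R^M .
\]
We say that the coordinate $y_{l,\alpha}$ has order $|\alpha|$. We need
two observations.
\begin{itemize}
\item The fields \eqref{eq:graph} annihilate $c$. So for $0\le|\alpha|<q$
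  each $\partial_i\partial_s^\alpha c_l$ is a linear combination of
  coordinates of $y$ of order at most $|\alpha|+1$, with coefficients
  that are fixed polynomials in $x$.
\item For fixed $x\in U$ the linear map $Q\mapsto y(x,Q)$ is invertible.
  Indeed $y(x,Q)$ determines the derivatives of $Q$ of orders
  $1,\ldots,q$ at $u(x)$, and $Q(0)=0$. The inverse $Q=\Theta(x,y)$ is
  analytic on $U\times\R^M$.
\end{itemize}

\begin{Lem}\label{lem:rolle}
  Let $B$ be a concentric open ball with $\bar B\subset U$, and
  $0\le j\le q$. Let $G_1,\ldots,G_{\kappa-j}$ be real polynomials in
  $(x,y)$ of degree at most $d$, involving only coordinates of $y$ of
  order at most $q-j$, and let $a\in\R^j$. Denote by $\nu(Q)$ the number
  of non-degenerate solutions $x\in B$ of
  \begin{equation}\label{eq:system}
    G_i(x,y(x,Q))=0\quad(i\le\kappa-j),\qquad c_l(x)=a_l\quad(l\le j).
  \end{equation}
  Then the expectation of $\nu$ is at most $Cd^\kappa$, with $C$
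  independent of $d$, $a$ and the $G_i$.
\end{Lem}
\begin{proof}
  The function $\nu$ is lower semicontinuous, hence measurable. We use
  induction on $j$, for all $B$ at once.

  Let $j=0$. Choose $R$ with $|y(x,Q)|<R$ on $B\times[-1,1]^M$. Let
  $\Sigma$ be the set of $(x,y)\in B\times\{|y|<R\}$ where
  $G=(G_1,\ldots,G_\kappa)$ vanishes and has rank $\kappa$. This is a
  manifold of dimension $M$, and each solution counted by $\nu(Q)$ gives
  a point of $\Sigma\cap\Theta^{-1}(Q)$. As $\Theta$ is Lipschitz on
  $B\times\{|y|<R\}$, the area formula bounds $\int\nu\,\dd Q$ by a
  constant times $\vol_M\Sigma$.

  Consider the projections $\pi$ of $\Sigma$ to $M$ of the $\kappa+M$
  coordinates $x_1,\ldots,x_\kappa,y$. Then $\vol_M\Sigma$ is at most the
  sum over $\pi$ of the integrals of the number of regular
  $\pi$-preimages. Such a preimage is an isolated solution on
  $X\times\C^M$ of $G=0$ and $M$ linear equations, so by B\'ezout's
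  theorem there are at most $d^\kappa\deg X$ of them. The image of $\pi$
  lies in a fixed bounded set, and the case $j=0$ follows.

  Let $j\ge1$. Fix balls $B\Subset B'\Subset B''\Subset U$, all
  concentric. Omitting the equation $c_j=a_j$ from \eqref{eq:system}
  leaves $\kappa-1$ equations defining a set $\Gamma\subset U$. Perturb
  their right hand sides, and let $S$ be a concentric sphere between $B$
  and $B'$. By the theorems of Sard and Fubini we can choose a sequence
  of such perturbations tending to zero, and of spheres, so that for
  almost every $Q$ each resulting $\Gamma$ is a regular level curve
  transversal to the corresponding $S$. Non-degenerate solutions survive
  small perturbations. By Fatou's lemma we may therefore assume that
  $\Gamma$ is regular and transversal to $S$ for almost every $Q$.

  Let $J$ be the Jacobian of
  $(G_1,\ldots,G_{\kappa-j},c_1,\ldots,c_j)$ with respect to
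  $x_1,\ldots,x_\kappa$, after the substitution $y=y(x,Q)$. By the first
  observation, $J$ is given by a polynomial in $(x,y)$ of degree $O(d)$,
  independent of $Q$, involving orders at most $q-j+1$. On $\Gamma$ it is
  the derivative of $c_j$ along a nowhere vanishing tangent field.

  Put $b=\#(\Gamma\cap S)$. The part of $\Gamma$ inside $S$ consists of
  circles and $b/2$ arcs. Any $k$ solutions counted by $\nu(Q)$ thus cut
  out at least $k-b/2$ disjoint open arcs with $c_j=a_j$ at both ends. On
  each of them $c_j$ is non-constant, so $J$ takes both signs and
  attains every sufficiently small value. By Sard and Fubini there is a
  sequence $\eta_i\to0$ consisting of regular values of $J|_\Gamma$ for
  almost every $Q$. For these $Q$,
  \[
    \nu(Q)\le\tfrac12\#(\Gamma\cap S)
    +\liminf_{i\to\infty}\#(\Gamma\cap B''\cap\{J=\eta_i\}).
  \]
  Each term on the right counts non-degenerate solutions in $B''$ of a
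  system \eqref{eq:system} with $j-1$ in place of $j$ and degree $O(d)$.
  We conclude by Fatou's lemma and induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
  Apply Lemma~\ref{lem:rolle} with $j=q$, $G_i=P_i$ and $a=0$. The
  differential of $Q$ at $0$ is almost surely invertible. In that case
  every non-degenerate common zero of the $P_i$ on the local leaf
  $B\cap\{u=0\}$ is counted by $\nu(Q)$. So there are $O(d^\kappa)$ such
  zeros, and finitely many local leaves cover $K$.

  For the lower bound take an open subset of $K$ on which
  $x_1,\ldots,x_m$ are coordinates. Polynomials of degree at most $k$
  restrict to a space of dimension at least $r=\binom{k+\kappa}\kappa$ on
  this subset. Hence it contains points $p_1,\ldots,p_r$ for which there
  are polynomials $L_i$ of degree at most $k$ with
  $L_i(p_j)=\delta_{ij}$. The polynomials
  $P_l=\sum_iL_i^2\,(x_l-x_l(p_i))$ have degree at most $2k+1$, vanish at
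  every $p_j$, and satisfy $\dd P_l=\dd x_l$ there.
\end{proof}

\begin{Rem}\label{rem:uniform}
  The constant in Lemma~\ref{lem:rolle} depends only on $n$, the degrees
  of $X$, $\partial_j$ and $a_{ij}$, the radii of $B$ and $U$, and bounds
  on $U$ for $(\partial u/\partial s)^{-1}$ and for the derivatives of
  $u$ of order at most $q+1$.
\end{Rem}

\section{Logarithmic derivatives}\label{sec:logder}

For a disc $B$ we denote its radius by $\rad B$ and the concentric disc
of twice the radius by $2B$. Integrals over plane sets are taken with
respect to area. For a holomorphic function $F\not\equiv0$ we put
\[
  h_F=F'/F,\qquad N(F;B)=\frac1{\rad B}\int_B|h_F|.
\]
The number $N(F;B)$ is unchanged by affine changes of the coordinate. We
write $A\lesssim A'$ for $A=O(A')$.

\subsection{The area inequality}

\begin{Def}\label{def:filtration}
  A \emph{filtration of exponent} $\kappa\ge1$ is an increasing sequence
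  of finite dimensional spaces $V_1\subset V_2\subset\cdots$ of
  holomorphic functions on $\bar D_2$ such that
  \begin{enumerate}
  \item[(A1)] $1,z\in V_1$ and $V_d\cdot V_\ell\subset V_{d+\ell}$;
  \item[(A2)] $\dim V_d\ge\binom{d+\kappa}\kappa$;
  \item[(A3)] for some $C_0$, all $d$ and all non-zero $F,G\in V_d$,
    \[ \int_{D_2}|\Im(h_F\bar h_G)|\le C_0d^{2\kappa}. \]
  \end{enumerate}
\end{Def}

The integrand in (A3) is the absolute value of the Jacobian of
$(\log|F|,\log|G|)$, and also of $(\arg F,\arg G)$. All three conditions
persist, with the same $C_0$, when we pass to a subdisc and rescale it.

\begin{Lem}\label{lem:filtration}
  Let $\gamma:\bar D_2\to\C^n$ be an embedded piece of a non-singular
  trajectory of $\xi$, parametrized by an affine function of one of the
  coordinates $x_i$. Let $\kappa$ be the dimension of its Zariski closure
  $X$. Then $V_d=\{P\circ\gamma:\deg P\le d\}$ is a filtration of
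  exponent $\kappa$.
\end{Lem}
\begin{proof}
  (A1) is clear, and (A2) holds because $\kappa$ of the coordinates are
  algebraically independent on $X$. The trajectory is a leaf of the real
  fields $\xi,i\xi$ on $\R^{2n}$. In the coordinates $x,\bar x$ its
  Zariski closure lies in $X\times\bar X$, so it has dimension at most
  $2\kappa$. A regular preimage of $(\theta,\theta')$ under
  $(\arg F,\arg G)$ is a non-degenerate solution of
  $\Im(e^{-i\theta}F)=\Im(e^{-i\theta'}G)=0$. By Theorem~\ref{thm:real}
  there are $O(d^{2\kappa})$ of them. Integrating over
  $(\theta,\theta')$ gives (A3).
\end{proof}

Our goal for the rest of the paper is the following purely analytic
statement.

\begin{Thm}\label{thm:abstract}
  For a filtration of exponent $\kappa$, every non-zero $F\in V_d$
  satisfies $N(F;D_{1/2})\le Cd^\kappa$, where $C$ depends only on
  $\kappa$ and $C_0$.
\end{Thm}

\subsection{Basic estimates}

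\begin{Lem}\label{lem:basic}
  Let $F\not\equiv0$ be holomorphic on $\bar D_2$, and put $h=h_F$ and
  $N=N(F;D_2)$. Then, with absolute constants,
  \begin{enumerate}
  \item[(a)] $\norm h_{L^{3/2}(D)}\lesssim N$, and $N(F;B)\lesssim N$ for
    every disc $B\subset D$;
  \item[(b)] $\int_D|h(z+\zeta)-h(z)|\lesssim|\zeta|^{1/2}N$ for
    $|\zeta|\le1/2$;
  \item[(c)] $\log\max_{\bar D}|F|-\log\max_{\bar D(a,s)}|F|\lesssim
    N\log(1/s)$ if $D(a,s)\subset D$ and $s\le1/2$.
  \end{enumerate}
\end{Lem}
\begin{proof}
  The distribution $\db h$ is $\pi$ times the counting measure of the
  zeros of $F$. Testing it against a cutoff function shows that $F$ has
  $O(N)$ zeros $z_j$ in $D_{7/4}$. Write $h=h_0+\sum(z-z_j)^{-1}$. Then
  $h_0$ is holomorphic in $D_{7/4}$ with $L^1$-norm $O(N)$, so $h_0$ and
  $h_0'$ are $O(N)$ on $D_{3/2}$. Now (a) and (b) follow by summing the
  corresponding estimates for $(z-z_j)^{-1}$. For (c) write
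  $F=e^g\prod(z-z_j)$ with $g'=h_0$, and recall that a monic polynomial
  of degree $k$ has maximum at least $s^k$ on a disc of radius $s$.
\end{proof}

The next lemma says that if $N(G;\cdot)$ decays slower than linearly as
the disc shrinks, then $\log|G|$ must vary in the vertical direction.

\begin{Lem}\label{lem:vertical}
  For $0<\tau<1/2$ there are $\eta\in(0,1/4)$ and $c>0$ with the
  following property. If $G\not\equiv0$ is holomorphic on $\bar D$ and
  $N(G;D_\eta)>\eta^{1-\tau}N(G;D)$, then
  \[ \int_{D_{1/2}}|\Im h_G|\ge c\,N(G;D). \]
\end{Lem}
\begin{proof}
  Fix $\eta$ and suppose that no $c$ works. We obtain functions
  $h_k=h_{G_k}/N(G_k;D)$ with $\int_{D_\eta}|h_k|>\eta^{2-\tau}$ and
  $\Im h_k\to0$ in $L^1(D_{1/2})$. By Lemma~\ref{lem:basic}(a),(b) and
  the Kolmogorov--Riesz criterion, a subsequence converges in
  $L^1(D_{1/2})$ to a real function $h$ of norm at most $1$. Since
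  $\db h$ is a non-negative measure, $h$ is a non-decreasing function of
  $\Re z$ alone. So $|h|$ is bounded by an absolute constant on
  $D_{1/4}$, and $\eta^{2-\tau}\lesssim\eta^2$. This fails for small
  $\eta$.
\end{proof}

\subsection{Nearly linear functions}

\begin{Def}
  We say that $F$ is \emph{$\e$-linear on $B$ with slope} $v\ne0$ if the
  mean of $|h_F-v|$ over $B$ is at most $\e|v|$.
\end{Def}

Thus $\log|F|$ is close to $\Re(vz)$ plus a constant. On a subdisc of
radius $\theta\rad B$ such an $F$ is $\e\theta^{-2}$-linear with the same
slope.

\begin{Lem}\label{lem:zoom}
  Let $\Lambda$ be larger than an absolute constant,
  $L=\exp\sqrt{\log\Lambda}$ and $p\ge1$. Let $F$ be holomorphic and
  non-constant on $2B$, and suppose that
  $N(F;B')\le\Lambda^2N(F;B)$ whenever $2B'\subset2B$. Then $F$ is
  $L^{-p}$-linear with some slope $v$ on a disc $B_1$, where
  \[
    2B_1\subset2B,\qquad \rad B_1\ge L^{-2p-6}\rad B,\qquad
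    |v|\rad B\ge L^{-2}N(F;B).
  \]
\end{Lem}
\begin{proof}
  We may take $B=D$. Put $h=h_F$, $N=N(F;D)$ and
  $I=\lceil\sqrt{\log\Lambda}\rceil$. For some $a\in D$ the integral of
  $|h|$ over $D(a,2^{-I-1})$ is $\gtrsim4^{-I}N$. Its integral over
  $D(a,1/2)$ is at most $\Lambda^2N$. Hence for one of the $I$ radii
  $t=2^{-I-1},\ldots,1/4$,
  \[ \int_{D(a,2t)}|h|\lesssim L^2\int_{D(a,t)}|h|. \]
  Let $\theta=L^{-2p-5}$ and let $m(z)$ be the mean of $|h-h(z)|$ over
  $D(z,\theta t)$. By Lemma~\ref{lem:basic}(b),
  \[ \int_{D(a,t)}m\lesssim\theta^{1/2}L^2\int_{D(a,t)}|h|. \]
  The points of $D(a,t)$ where $|h|$ is at least half of its mean carry
  at least half of $\int_{D(a,t)}|h|$. So one of them, say $z_0$, has
  $m(z_0)\lesssim L^{-p-1/2}|h(z_0)|$. Take $B_1=D(z_0,\theta t)$ and
  $v=h(z_0)$. The remaining assertions follow from
  $|v|\gtrsim4^{-I}N$ and $2^I\le2L^{0.7}$.
\end{proof}

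\section{Weighted approximation}\label{sec:approx}

In this section $(V_d)$ is a filtration whose elements are holomorphic
on $D_4$. Constants are absolute, except in
Proposition~\ref{prop:slope}. For a bounded subharmonic function $\psi$
on $D$ we put
\[ \norm f_{r,\psi}^2=\int_{D_r}|f|^2e^{-2\psi}. \]
We use two classical results, in both of which the constants are
independent of $\psi$. By H\"ormander's theorem
\cite[Theorem~4.4.2]{hormander}, the equation $\db u=f$ has a solution
on $D$ with $\norm u_{1,\psi}\lesssim\norm f_{1,\psi}$. By the
Ohsawa--Takegoshi theorem \cite{ot}, for each $a\in D_{1/2}$ there is a
holomorphic $f$ on $D$ with $f(a)=e^{\psi(a)}$ and
$\norm f_{1,\psi}\lesssim1$.

\subsection{Dense spaces and active spaces}

\begin{Def}
  The space $V_k$ is \emph{$(r,\rho)$-dense} if there is a subharmonic
  function $\psi$ on $D$, with Lipschitz constant at most $e^{\rho/4}$,
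  such that for every holomorphic $f$ on $D$
  \[ \min_{g\in V_k}\norm{f-g}_{r,\psi}\le e^{-\rho}\norm f_{1,\psi}. \]
\end{Def}

This property persists if $r$ decreases or $k$ increases. Taylor
expansion with $\psi=0$ shows that
\begin{equation}\label{eq:taylor}
  V_k\text{ is $(3/4,\rho)$-dense whenever }k\ge4\rho.
\end{equation}

\begin{Def}
  The space $V_\ell$ is \emph{$(s,T)$-active} if for every $a\in D$ it
  contains a function $F$ with
  \[
    \max_{\bar D(a,s)}|F|=1,\qquad
    \max_{\bar D(a,2s)}|F|\ge\exp(s^{3/2}T),\qquad
    \max_{\bar D_2}|F|\le e^T.
  \]
\end{Def}

\begin{Lem}\label{lem:active}
  Let $s\le1/256$ and let $\e/s^3$ be sufficiently small. If $F\in V_\ell$
  is $\e$-linear on $D_4$ with slope $v$, then $V_\ell$ is
  $(s,4|v|)$-active.
\end{Lem}
\begin{proof}
  The function $u=\log|F|-\Re(vz)$ is subharmonic and
  $|\nabla u|=|h_F-v|$. By the Poincar\'e inequality we may multiply $F$
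  by a constant so that $\int_{D_4}|u|\lesssim\e|v|$. Put $E=s|v|/8$.
  Then $u\le E$ on $D_3$ by the sub-mean value property, and every disc
  of radius $s/4$ in $D_3$ contains a point where $u\ge-E$. For $a\in D$
  we deduce
  \begin{gather*}
    -(1+s)|v|-E\le\log\max_{\bar D(a,s)}|F|\le\Re(va)+s|v|+E,\\
    \log\max_{\bar D(a,2s)}|F|\ge\Re(va)+\tfrac32s|v|-E,\qquad
    \log\max_{\bar D_2}|F|\le2|v|+E.
  \end{gather*}
  Since $s|v|/4\ge4s^{3/2}|v|$, a multiple of $F$ has the required
  properties.
\end{proof}

\subsection{Doubling the order of approximation}

We first let the weight grow, at a small cost in precision. The division
argument is in the style of H\"ormander's treatment of the corona problem
\cite{hormander:gen}. What matters for us is that the cost is only
polynomial in the number $A$ of powers.

\begin{Lem}\label{lem:division}
  Suppose that every holomorphic $f$ on $D$ is within
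  $\theta\norm f_{1,\psi}$ of $V_k$ in the norm $\norm\cdot_{r,\psi}$.
  Let $F\in V_\ell$ satisfy $|F|\le e^T$ on $D_2$, where $T\ge0$. Put
  $w=\log^+|F|$ and let $A\ge1$ be an integer. Then the same statement
  holds with $V_k,\psi,\theta$ replaced by $V_{k+A\ell}$, $\psi+Aw$ and
  $O(A^2e^{2T}\theta)$.
\end{Lem}
\begin{proof}
  Let $\norm f_{1,\psi+Aw}=1$. Fix a smooth function
  $\chi_0:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on
  $[1,\infty)$, and put $\chi=\chi_0(A\log|F|)$. On the support of
  $\db\chi$ we have $|F|\ge1$ and $Aw\le1$, and by the Cauchy estimate
  $|\db\chi|\lesssim Ae^T$. So for $1\le a\le A$ we can solve
  \[
    \db u_a=F^{-a}f\,\db\chi,\qquad\norm{u_a}_{1,\psi}\lesssim Ae^T.
  \]
  The functions
  \[
    f_0=(1-\chi)f+Fu_1,\qquad f_a=Fu_{a+1}-u_a\quad(0<a<A),\qquad
    f_A=F^{-A}\chi f-u_A
  \]
  are holomorphic on $D$, and $f=\sum_{a=0}^AF^af_a$. We have $Aw\le1$
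  where $\chi\ne1$, and $|F|^A=e^{Aw}$ where $\chi\ne0$. Therefore
  $\norm{f_a}_{1,\psi}\lesssim Ae^{2T}$ for all $a$. Approximate each
  $f_a$ by $g_a\in V_k$. As $|F|^a\le e^{Aw}$,
  \[
    \Big\Vert f-\sum_aF^ag_a\Big\Vert_{r,\psi+Aw}
    \le\sum_a\norm{f_a-g_a}_{r,\psi}\lesssim A^2e^{2T}\theta.\qedhere
  \]
\end{proof}

The Laplacian gained by the weight can now be traded for precision.

\begin{Prop}\label{prop:boost}
  There is an absolute constant $0<c_1<1/256$ with the following property.
  Let
  \[
    \tfrac14\le r-\delta<r\le\tfrac34,\qquad 0<s\le c_1\delta^4,\qquad
    1\le T\le s^3\rho.
  \]
  If $V_k$ is $(r,\rho)$-dense and $V_\ell$ is $(s,T)$-active, then
  $V_{k'}$ is $(r-\delta,2\rho)$-dense for some
  $k'=k+O(s^{-2}\ell\rho/T)$.
\end{Prop}
\begin{proof}
  We take $c_1$ as small as the argument requires. Note that
  $\rho\ge s^{-3}$ is then large.

  \emph{Step 1: the new weight.} Cover $D_r$ by $O(s^{-2})$ squares $S$
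  of a grid of side $8s$, with centers $a_S\in D$. Let $F_S\in V_\ell$ be
  given by activity at $a_S$, and put $w_S=\log^+|F_S|$. With $\psi$ the
  weight given by density, let
  \[
    A=\lceil\rho/T\rceil,\qquad \Psi=\psi+A\sum_Sw_S .
  \]
  The Lipschitz constant of $\Psi$ is at most
  $e^{\rho/4}+O(s^{-2}Ae^T)\le e^{\rho/2}$. Apply
  Lemma~\ref{lem:division} once for each $S$. The degree grows to
  $k'=k+O(s^{-2}A\ell)$. The logarithm of the error grows by
  \[
    O\big(s^{-2}(T+\log\rho)\big)=O(s\rho+\rho^{2/3}\log\rho)\le\rho/4.
  \]
  Thus for every holomorphic $f$ on $D$,
  \begin{equation}\label{eq:step1}
    \min_{g\in V_{k'}}\norm{f-g}_{r,\Psi}\le e^{-3\rho/4}\norm f_{1,\Psi}.
  \end{equation}

  \emph{Step 2: a bump under the weight.} Choose a smooth $b_0\ge0$,
  supported in $D_{r-\delta/2}$ and equal to $3\rho$ on $D_{r-\delta}$,
  with $|\Delta b_0|\lesssim\rho\delta^{-2}$. We construct $b$ such that
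  \begin{equation}\label{eq:bump}
    |b-b_0|\le\rho/20\ \text{ on }D,\qquad
    \Psi-b\ \text{ is subharmonic on }D.
  \end{equation}
  Let $\mu_S$ be the restriction of $\frac1{2\pi}(\Delta b_0)^+$ to $S$.
  Its mass is $|\mu_S|\lesssim\rho s^2\delta^{-2}$. Let $\nu_S$ be the
  restriction of $\frac1{2\pi}\Delta w_S$ to $D(a_S,4s)$. The function
  $w_S\ge0$ vanishes on $D(a_S,s)$ and reaches $s^{3/2}T$ on
  $\bar D(a_S,2s)$. By the Poisson inequality its mean on the circle of
  radius $4s$ is at least $s^{3/2}T/3$, and Jensen's formula gives
  $|\nu_S|\gtrsim s^{3/2}T$. Hence
  \[
    \theta_S:=|\mu_S|/|\nu_S|\lesssim s^{1/2}\delta^{-2}\rho/T,
    \qquad\text{so}\quad\theta_S\le A.
  \]
  Define
  \[
    b(z)=b_0(z)+\sum_S\int\log|z-\zeta|\,\dd(\theta_S\nu_S-\mu_S)(\zeta).
  \]
  Then $\Delta b\le2\pi\sum\theta_S\nu_S\le A\sum\Delta w_S$, which gives
  the second part of \eqref{eq:bump}.

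  Each measure $\theta_S\nu_S-\mu_S$ has total mass zero and is supported
  in $D(a_S,6s)$. If $|z-a_S|\ge12s$, its potential at $z$ is therefore
  $O(|\mu_S|s/|z-a_S|)$. These terms add up to $O(\rho s\delta^{-2})$.
  There remain $O(1)$ squares. For these the potential of $\mu_S$ is
  $O(\rho\delta^{-2}s^2\log(1/s))$. Since $0\le w_S\le T$ on $D_2$, the
  Green potential of $\nu_S$ in $D_2$ is at most $T$ by the Riesz
  decomposition. For $z\in D$ and $|z-\zeta|\le20s$ the Green function of
  $D_2$ is at least $\log(1/|z-\zeta|)\ge0$. So the potential of
  $\theta_S\nu_S$ at $z$ has absolute value at most $\theta_ST$.
  Altogether $|b-b_0|\lesssim\rho s^{1/2}\delta^{-2}\le\sqrt{c_1}\,\rho$,
  which proves \eqref{eq:bump}.

  \emph{Step 3: correcting the error.} Let $E\le1$ be the supremum of
  $\min_{g\in V_{k'}}\norm{f-g}_{r-\delta,\Psi}$ over holomorphic $f$
  with $\norm f_{1,\Psi}\le1$. Given such an $f$, take $g$ as in
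  \eqref{eq:step1}. Let $\chi:D\to[0,1]$ be smooth, supported in $D_r$ and
  equal to $1$ on $D_{r-\delta/2}$, with $|\db\chi|\lesssim1/\delta$.
  Solve $\db u=(f-g)\db\chi$ with the weight $\Psi-b$. Since
  $b\le\rho/20$ where $\db\chi\ne0$,
  \[ \norm u_{1,\Psi-b}\lesssim\delta^{-1}e^{\rho/20-3\rho/4}. \]
  We have $b\ge-\rho/20$ on $D$, $b\ge3\rho-\rho/20$ on $D_{r-\delta}$,
  and $\delta^{-1}\le\rho$. It follows that
  \[ \norm u_{1,\Psi}\le\tfrac14,\qquad\norm u_{r-\delta,\Psi}\le e^{-3\rho}. \]
  The function $f_1=\chi(f-g)-u$ is holomorphic on $D$ with
  $\norm{f_1}_{1,\Psi}\le1/2$, and $f=g+f_1+u$ on $D_{r-\delta}$.
  Approximating $f_1$ we find $E\le E/2+e^{-3\rho}$. Thus
  $E\le e^{-2\rho}$.
\end{proof}

\subsection{Density bounds slopes}

We now combine density with (A3). The proof compares two Bergman
functions, much as in Demailly's approximation theorem \cite{demailly}.

\begin{Prop}\label{prop:slope}
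  Let $\rho$ and $1/\e$ be larger than an absolute constant. If $V_k$ is
  $(1/4,\rho)$-dense and $F\in V_k$ is $\e$-linear on $D_4$ with slope
  $v$, then $\rho|v|\lesssim C_0k^{2\kappa}$.
\end{Prop}
\begin{proof}
  After a rotation $v>0$. Let $\psi$ be the weight given by density and
  $\Pi$ the orthogonal projection to $V_k$ for $\norm\cdot_{1/4,\psi}$.
  The mean value inequality on discs of radius $e^{-\rho/4}$, where
  $\psi$ varies by $O(1)$, gives
  \begin{equation}\label{eq:pointwise}
    |f(z)-\Pi f(z)|\lesssim e^{\psi(z)-3\rho/4}\norm f_{1,\psi},
    \qquad z\in D_{1/8}.
  \end{equation}
  Put $\lambda=\rho/4$ and $\omega(z)=e^{-i\lambda z}$. Taking suprema
  over holomorphic $f$ with $\norm f_{1,\psi}\le1$, define
  \[
    u_0=\log\sup|f|,\qquad u_1=\log\sup|\Pi f|,\qquad
    u_2=\log\sup|\Pi(\omega f)|.
  \]
  By Ohsawa--Takegoshi $u_0\ge\psi-O(1)$ on $D_{1/8}$. Since
  $e^{-\lambda}\le|\omega|\le e^\lambda$ on $D$, \eqref{eq:pointwise}
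  shows that $u_1=u_0+O(1)$ and $u_2=u_0+\log|\omega|+O(1)$ there. Thus
  \begin{equation}\label{eq:difference}
    u_2-u_1=\lambda\Im z+O(1)\qquad\text{on }D_{1/8}.
  \end{equation}

  Fix a smooth $\chi\ge0$, not identically zero, supported in $D_{1/8}$,
  and put $w=\log|F|$. For non-zero $G\in V_k$, Stokes' formula and (A3)
  give
  \begin{equation}\label{eq:stokes}
    \Big|\int\log|G|\,\dd\chi\wedge\dd w\Big|
    =\Big|\int\chi\,\dd\log|G|\wedge\dd w\Big|\lesssim C_0k^{2\kappa}.
  \end{equation}
  (A circle of radius $t$ around a zero of $FG$ contributes
  $O(t\log(1/t))$, because the tangential derivative of $w$ on it is
  bounded.) Each of $u_1,u_2$ has the form $\frac12\log\sum_j|G_j|^2$ with
  finitely many $G_j\in V_k$. Up to an additive constant it is therefore
  the expectation of $\log|\sum g_jG_j|$, for independent standard
  complex Gaussians $g_j$. Averaging \eqref{eq:stokes} we get
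  \[
    \Big|\int(u_2-u_1)\,\dd\chi\wedge\dd w\Big|\lesssim C_0k^{2\kappa}.
  \]
  By \eqref{eq:difference} and integration by parts, the left hand side
  is
  \[
    \lambda\Big|\int\chi\Re h_F\Big|+O\Big(\int_D|h_F|\Big)
    =\lambda v\Big(\int\chi+O(\e)\Big)+O(v)\gtrsim\rho v.\qedhere
  \]
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first prove Theorem~\ref{thm:abstract}. In
\secref{sec:setup}--\secref{sec:end} constants depend only on $\kappa$
and $C_0$.

\subsection{Setup}\label{sec:setup}

Call a disc $B$ \emph{admissible} if $2B\subset D$. Apply (A3) with
$G=z-10$ and $G=z-10i$. The two gradients of $\log|G|$ are uniformly
transversal on $D_2$, so $N(F;D_2)\lesssim d^{2\kappa}$ for non-zero
$F\in V_d$. By Lemma~\ref{lem:basic}(a),
\begin{equation}\label{eq:crude}
  N(F;B)\lesssim d^{2\kappa}\qquad\text{for every admissible }B.
\end{equation}
Fix $d_0$. By \eqref{eq:crude} the following number is finite:
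\begin{equation}\label{eq:Lambda}
  \Lambda=\sup\big\{N(F;B)/\ell^\kappa:\ 1\le\ell\le d_0,\
  0\ne F\in V_\ell,\ B\text{ admissible}\big\}.
\end{equation}
It suffices to bound $\Lambda$ independently of $d_0$. We assume that
$\Lambda$ is sufficiently large in terms of $\kappa$ and $C_0$, and
derive a contradiction. Put
\[ \tau=(2\kappa+6)^{-2},\qquad L=\exp\sqrt{\log\Lambda}. \]
Note that $L$ grows faster than any power of $\log\Lambda$ and slower
than any positive power of $\Lambda$. Choose $d\le d_0$, $F_0\in V_d$ and
an admissible disc $B^0$ with $N(F_0;B^0)\ge\Lambda d^\kappa/2$. By
\eqref{eq:crude},
\begin{equation}\label{eq:d-large}
  d\gtrsim\Lambda^{1/\kappa}.
\end{equation}
We will repeatedly use the following consequence of (A2): for any point
$a$, some non-zero $G\in V_\ell$ vanishes at $a$ to order at least
$\ell^\kappa/\kappa!$.

\subsection{A first order of approximation}

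\begin{Lem}\label{lem:initial}
  Rescale the coordinate so that a given admissible disc becomes $D_4$.
  Then $V_k$ is $(1/2,\rho_0)$-dense for some $k=O(d)$, where
  \[ \rho_0=\max\big(d,\ (d/\Lambda^6)^\kappa\big). \]
\end{Lem}
\begin{proof}
  If $\rho_0=d$ use \eqref{eq:taylor}. Otherwise put, for $j\ge1$,
  \[
    \rho_j=2^{-j}\rho_0,\qquad\delta_j=1/(8j^2),\qquad
    s_j=c_1\delta_j^4/\Lambda.
  \]
  Let $j_0\ge0$ be the largest integer such that $\rho_j\ge s_j^{-5}$ for
  all $1\le j\le j_0$. Then $j_0\le\log_2\rho_0$ and
  \[
    \rho_{j_0}<2s_{j_0+1}^{-5}\lesssim\Lambda^5(j_0+1)^{40}
    \lesssim\Lambda^5\rho_0^{1/\kappa}\le d.
  \]
  By \eqref{eq:taylor}, a space of degree $O(d)$ is
  $(3/4,\rho_{j_0})$-dense.

  For $j=j_0,\ldots,1$ we pass from $\rho_j$ to $\rho_{j-1}$ by
  Proposition~\ref{prop:boost}, with $\delta=\delta_j$, $s=s_j$ and
  \[
    \ell=\lfloor(s^5\rho_j)^{1/\kappa}\rfloor,\qquad T=s^{-4/3}\ell^\kappa.
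  \]
  Here $1\le\ell\le d$ and $1\le T\le s^3\rho_j$. To see that $V_\ell$ is
  $(s,T)$-active, take $a\in D$ and $G\in V_\ell$ vanishing at $a$ to
  order at least $\ell^\kappa/\kappa!$, with maximum $1$ on
  $\bar D(a,s)$. The Schwarz lemma gives
  \[
    \log\max_{\bar D(a,2s)}|G|\ge\frac{\log2}{\kappa!}\,\ell^\kappa
    \ge s^{1/6}\ell^\kappa=s^{3/2}T.
  \]
  By \eqref{eq:Lambda} and Lemma~\ref{lem:basic}(c),
  $\log\max_{\bar D_2}|G|\lesssim\Lambda\ell^\kappa\log(1/s)$. This is at
  most $T$ because $\Lambda\le1/s$ and $s$ is small.

  The step with index $j$ raises the degree by
  \[
    O(s^{-2}\ell\rho_j/T)=O(s^{-6}\rho_j^{1/\kappa})
    =O(j^{48}2^{-j/\kappa}d).
  \]
  These increments add up to $O(d)$, and $\sum\delta_j<1/4$.
\end{proof}

\subsection{Large slopes in lower degrees}

\begin{Lem}\label{lem:descent}
  Let $1\le\ell\le k\le d_0$, and let $F\in V_k$ be $L^{-1}$-linear with
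  slope $v$ on an admissible disc $B$. Then there are a non-zero
  $G\in V_\ell$ and a disc $B'$ with $2B'\subset B$ and
  $\rad B'=\frac14\rad B$ such that
  \[
    N(G;B')\gtrsim\ell^\kappa\quad\text{and}\quad
    N(G;B')\gtrsim(\ell/k)^{2\kappa}\Lambda^{-2\tau}|v|\rad B.
  \]
\end{Lem}
\begin{proof}
  Change the coordinate so that $B=D$ and $v>0$. By the Hardy--Littlewood
  maximal inequality there is $a\in D_{1/2}$ such that the mean of
  $|h_F-v|$ over $D(a,s)$ is $O(v/L)$ for all $s\le1/2$. Take
  $G\in V_\ell$ vanishing at $a$ to order $\mu\ge\ell^\kappa/\kappa!$.
  Put $B'=D(a,1/4)$, $N(s)=N(G;D(a,s))$ and $M=N(1/4)$. By the argument
  principle $N(s)\ge2\pi\mu$ for all $s\le1/4$, which proves the first
  inequality. By \eqref{eq:Lambda}, $M\lesssim\Lambda\mu$.

  Take $\eta,c$ from Lemma~\ref{lem:vertical}. As $N(s)$ is bounded
  below, there is a first term $s$ of the sequence $\eta^i/4$, $i\ge0$,
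  with $N(\eta s)>\eta^{1-\tau}N(s)$. For this $s$ we have
  $\mu\le N(s)\le(4s)^{1-\tau}M$, and so
  \begin{equation}\label{eq:s-large}
    4s\ge(\mu/M)^{1+2\tau}\gtrsim\Lambda^{-2\tau}\mu/M.
  \end{equation}
  Lemma~\ref{lem:vertical} gives $\int_{D(a,s/2)}|\Im h_G|\ge csN(s)$.

  The subset $E\subset D(a,s/2)$ where $|h_F-v|>vL^{-1/2}$ has area
  $O(L^{-1/2}s^2)$. By Lemma~\ref{lem:basic}(a) and H\"older's
  inequality, $\int_E|h_G|\lesssim L^{-1/6}sN(s)$. Outside $E$ we have
  $|\Im(h_F\bar h_G)|\ge v|\Im h_G|-vL^{-1/2}|h_G|$. Hence (A3) and
  \eqref{eq:s-large} yield
  \[
    k^{2\kappa}\gtrsim\big(c-O(L^{-1/6})\big)vsN(s)\gtrsim vs\mu
    \gtrsim v\Lambda^{-2\tau}\ell^{2\kappa}/M.\qedhere
  \]
\end{proof}

Put $J=8/\tau$ and $k_i=\lceil d\Lambda^{-i\tau}\rceil$ for
$0\le i\le J$. Then $k_0=d$ and $k_{i+1}\ge\frac12\Lambda^{-\tau}k_i$.

\begin{Lem}\label{lem:chain}
  There are an admissible disc, which we rescale to $D_4$, and functions
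  $F_i\in V_{k_i}$ for $0\le i\le J$ which are $L^{-1}$-linear on $D_4$
  with slopes $v_i$ satisfying
  \begin{equation}\label{eq:chain}
    |v_0|\ge\Lambda^{1-\tau}d^\kappa,\qquad
    |v_{i+1}|\ge\Lambda^{-(2\kappa+3)\tau}|v_i|.
  \end{equation}
\end{Lem}
\begin{proof}
  Define $p_J,\ldots,p_0$ by $p_i=1+\sum_{j>i}(4p_j+14)$. These numbers
  depend only on $\kappa$. By \eqref{eq:Lambda}, Lemma~\ref{lem:zoom}
  applies to any $G\in V_\ell$, $\ell\le d_0$, on an admissible disc $B$
  with $N(G;B)\gtrsim\ell^\kappa$. Applied to $F_0$ on $B^0$ it gives an
  admissible disc $B_0$ on which $F_0$ is $L^{-p_0}$-linear.

  Suppose $F_i$ is $L^{-p_i}$-linear on $B_i$ with slope $v_i$. Let
  $F_{i+1}\in V_{k_{i+1}}$ and $B'$ be given by Lemma~\ref{lem:descent},
  and apply Lemma~\ref{lem:zoom} to them with $p=p_{i+1}$. We obtain an
  admissible disc $B_{i+1}\subset B_i$ of radius at least
  $L^{-2p_{i+1}-7}\rad B_i$, on which $F_{i+1}$ is $L^{-p_{i+1}}$-linear
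  with slope
  \[ |v_{i+1}|\gtrsim L^{-2}\Lambda^{-(2\kappa+2)\tau}|v_i|. \]
  By the choice of the $p_i$, every $F_i$ is $L^{-1}$-linear on $B_J$.
  Moreover $|v_0|\rad B_J\ge L^{-O(1)}\Lambda d^\kappa$. Rescaling $B_J$
  to $D_4$ multiplies all slopes by $\frac14\rad B_J$, and
  \eqref{eq:chain} follows.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:abstract}}
\label{sec:end}

We work in the coordinate of Lemma~\ref{lem:chain}. Since
$|v_i|\lesssim N(F_i;D_4)$, \eqref{eq:crude} and \eqref{eq:Lambda} give
\begin{equation}\label{eq:slopes}
  |v_i|\lesssim\min(k_i^{2\kappa},\Lambda k_i^\kappa).
\end{equation}
Let $\rho_0$ be as in Lemma~\ref{lem:initial}. We claim that
$|v_J|\le\Lambda^{-\tau}\rho_0$. If $d\ge\Lambda^8$ then
$k_J\le2d\Lambda^{-8}$, so
$|v_J|\lesssim\Lambda^{1-8\kappa}d^\kappa\le\Lambda^{-1}\rho_0$.
Otherwise $k_J=1$ and $|v_J|=O(1)$, while
$\rho_0\gtrsim\Lambda^{1/\kappa}$ by \eqref{eq:d-large}. This proves the
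claim.

Put $\delta=(\log\Lambda)^{-2}$ and $s=c_1\delta^4$. Starting from
Lemma~\ref{lem:initial}, we repeat the following step. Suppose that $V_k$
is $(r,\rho)$-dense with $\rho\ge\rho_0$. Let $i$ be the least index with
$|v_i|\le\Lambda^{-\tau}\rho$, which exists by the claim. If
$i\le2\kappa+5$ we stop. Otherwise, by \eqref{eq:chain} and the
minimality of $i$,
\[
  \Lambda^{-(2\kappa+4)\tau}\rho\le|v_i|\le\Lambda^{-\tau}\rho.
\]
As $(2\kappa+6)\tau<1/\kappa$, \eqref{eq:d-large} shows that $T=4|v_i|$
satisfies $1\le T\le s^3\rho$, and that
$k_i\le2d\Lambda^{-(2\kappa+6)\tau}$. By Lemma~\ref{lem:active} the space
$V_{k_i}$ is $(s,T)$-active. Proposition~\ref{prop:boost} now replaces
$(r,\rho)$ by $(r-\delta,2\rho)$, and raises the degree by
\[ O\big(s^{-2}k_i\Lambda^{(2\kappa+4)\tau}\big)=O(s^{-2}\Lambda^{-2\tau}d). \]

A step is taken only if $\rho<\Lambda^\tau|v_0|\lesssim\Lambda^2d^\kappa$.
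Since $\rho_0\ge\Lambda^{-6\kappa}d^\kappa$, there are $O(\log\Lambda)$
steps. So $r$ never drops below $1/4$ and the degree remains $O(d)$. When
we stop, some $V_k$ with $d\le k=O(d)$ is $(1/4,\rho)$-dense with
\[
  \rho\ge|v_i|\ge\Lambda^{-(2\kappa+5)(2\kappa+3)\tau}|v_0|.
\]
Apply Proposition~\ref{prop:slope} to $F_0$. By \eqref{eq:chain} and
$(2\kappa+5)(2\kappa+3)+2\le1/\tau$,
\[
  d^{2\kappa}\gtrsim\rho|v_0|
  \ge\Lambda^{2-2\tau-(2\kappa+5)(2\kappa+3)\tau}d^{2\kappa}
  \ge\Lambda d^{2\kappa}.
\]
This is absurd for large $\Lambda$, and Theorem~\ref{thm:abstract} is
proved.\qed

\subsection{Parametrized trajectories}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  We may assume that $\phi$ is non-constant. Choose $R>1$ such that
  $\phi$ is holomorphic on $\bar D_R$ and neither $\phi'$ nor
  $\xi\circ\phi$ vanishes on $|z|=R$. Near each point of this circle some
  $x_i\circ\phi$ is a local coordinate, so Lemma~\ref{lem:filtration} and
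  Theorem~\ref{thm:abstract} apply there with $\kappa=\kappa(\phi)$. A
  fixed conformal change of coordinate alters $\int|h_F|$ by a bounded
  factor. By compactness there is $0<t<R-1$ such that $F=P\circ\phi$
  satisfies
  \[ \int_{R-t<|z|<R+t}|h_F|=O(d^\kappa), \]
  with $t$ and the constant depending only on $\phi$. Averaging the
  argument principle over the circles of radius between $R$ and $R+t$
  shows that $F$ has $O(d^\kappa)$ zeros $z_j$ in $D_R$. This proves
  \eqref{eq:main}. The function $h_F-\sum(z-z_j)^{-1}$ is holomorphic in
  $D_R$ and has $L^1$-norm $O(d^\kappa)$ on $R-t<|z|<R$. By Cauchy's
  formula it is $O(d^\kappa)$ on $\bar D$. Now \eqref{eq:bernstein}
  follows as in Lemma~\ref{lem:basic}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
  We may assume $\delta\ge1$. For each $k$, the Wronskian at $t=0$ of the
  monomials of degree at most $k$ in $(t,y(t))$ is a polynomial in $y(0)$
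  and the coefficients of $f$. This polynomial is not identically zero.
  Indeed, for $y_i=e^{\lambda_it}$ with $\Q$-independent $\lambda_i$, the
  monomials form a basis of solutions of a linear equation with constant
  coefficients. By Baire's theorem an arbitrarily small perturbation of
  $f$ and $y(0)$ makes the graph of $y$ Zariski dense in $\C^n$. The
  perturbed solution exists on $D_{7/4}$, and by Hurwitz's theorem it
  suffices to count the zeros in $D_{5/4}$ after the perturbation.

  Let $|t_0|\le3/2$. Let $u(t,y)$ be the value at time $t_0$ of the
  solution through $(t,y)$, minus $y(t_0)$. This first integral is
  holomorphic and bounded on a polydisc around $(t_0,y(t_0))$, and
  $\partial u/\partial y$ is close to the identity there. The radius and
  the bounds depend only on $n,\delta,R$. Apply Lemma~\ref{lem:rolle} and
  Remark~\ref{rem:uniform} on $\R^{2n}$, with $m=2$. As in
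  Lemma~\ref{lem:filtration} we obtain a filtration of exponent $n$ on a
  disc around $t_0$, where the radius of the disc and $C_0$ depend only
  on $n,\delta,R$. By Theorem~\ref{thm:abstract} the function
  $F=P(t,y(t))$ satisfies $\int_{D_{3/2}}|h_F|\le C(n,\delta,R)d^n$. The
  argument principle completes the proof.
\end{proof}

\subsection{Concluding remarks}

Theorem~\ref{thm:real} applies to a complex leaf of any dimension $m$,
viewed as a real leaf. It bounds the number of non-degenerate solutions
of $m$ holomorphic equations of degree $d$ by $O(d^{2\kappa})$. We expect
that $O(d^\kappa)$ holds here too, but we have proved this only for
$m=1$. We have also made no attempt to compute the dependence of the
constant in Theorem~\ref{thm:uniform} on $n$, $\delta$ and $R$.

\end{document}
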